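\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title{Optimal weak $\eps$-nets for Leray complexes\\ and the topological $(p,q)$-theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    We prove that every finite family of sets with a $d$-Leray nerve, for example, every good cover in $\R^d$, has weak $\eps$-nets of size $O(\eps^{-d})$. For $d$-Leray nerves this is optimal up to a constant factor for every $d$. For good covers in the plane it is optimal up to a logarithmic factor, so these can need polynomially larger nets than convex sets.
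    As a consequence, we determine the best bound in the $(p,q)$-theorem of Alon, Kalai, Matou\v{s}ek and Meshulam for $d$-Leray complexes whenever $q>d$ and $\log p\le q\le p/2$: it is $\Theta(p+(p/q)^d)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{nerve} of a finite family of nonempty sets is the hypergraph whose vertices are the members of the family and whose edges are the subfamilies with a common point. Unless stated otherwise, our hypergraphs are of this kind: they are finite and downwards closed, and every vertex forms an edge. Thus they are also simplicial complexes.

As in \cite{JP}, we write $V(\HH)$ for the vertex set of $\HH$, $\HH[S]$ for the subhypergraph spanned by $S\subset V(\HH)$, and $\HH^{(q)}$ for the $q$-uniform part of $\HH$. Let $\rho(\HH)$ be the least number of edges that cover $V(\HH)$. Let $\rho^*(\HH)$ be the least total weight of a nonnegative weighting of the edges in which the edges containing any given vertex weigh at least $1$ together. For a nerve, these are the piercing number and the fractional piercing number of the family. Throughout, $d\ge1$, and constants hidden in asymptotic notation depend only on $d$, unless indicated otherwise.

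The $(p,q)$-theorem of Alon and Kleitman \cite{AK} bounds $\rho(\HH)$ when $\HH$ is the nerve of convex sets in $\R^d$, $p\ge q\ge d+1$, and $\HH^{(q)}$ has no independent set of size $p$. Jung and P\'alv\"olgyi \cite{JP} showed, for arbitrary hypergraphs, that such a theorem together with a fractional Helly theorem yields its own infinite version. Here we ask how strong the finite theorem is in an abstract setting. Its proof first bounds $\rho^*$ by a fractional Helly theorem, and then bounds $\rho$ in terms of $\rho^*$. The second step is the \emph{weak $\eps$-net theorem}, with $\eps=1/\rho^*$.

For convex sets in $\R^d$, Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} proved that $\rho=O((\rho^*)^{d+1})$. Chazelle et al.\ \cite{CEGGSW} reduced the exponent to $d$ at the cost of a polylogarithmic factor. Rubin \cite{Rubin2,RubinD} reduced it to $3/2+o(1)$ in the plane, and to about $d-1/2$ in higher dimensions. From below, Bhore, Browne and Zheng \cite{BBZ} recently showed that the exponent is at least $\sqrt{d/2}-O(1)$.\\

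The usual topological abstraction of convexity is the following. Fix a field $\K$ of coefficients. A hypergraph $\HH$ is \emph{$d$-Leray} if $\tilde H_i(\HH[S])=0$ for every $S\subset V(\HH)$ and every $i\ge d$. A \emph{good cover} in $\R^d$ is a finite family of nonempty open sets, or of nonempty compact polyhedra, in which every nonempty intersection of members is contractible. By the nerve theorem, the nerve of a good cover in $\R^d$ is $d$-Leray.

\begin{theorem}[Alon, Kalai, Matou\v{s}ek and Meshulam \cite{AKMM}]\label{thm:AKMM}
    For every $d$ there is a $c(d)$ such that every $d$-Leray hypergraph satisfies $\rho=O((\rho^*)^{c(d)})$. Moreover, the $(p,q)$-theorem holds for $d$-Leray hypergraphs whenever $p\ge q\ge d+1$.
\end{theorem}

The exponent given by their proof is at least exponential in $d$. Holmsen and Lee \cite{HL} proved a weak $\eps$-net theorem for all convexity spaces of bounded Radon number, and much better exponents were recently obtained for convexity spaces that satisfy a separation axiom \cite{KS,CHJL}. We determine the right exponent in Theorem~\ref{thm:AKMM}.

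\begin{theorem}\label{thm:main}
    Every $d$-Leray hypergraph $\HH$ satisfies $\rho(\HH)=O(\rho^*(\HH)^d)$.
\end{theorem}

This is best possible up to the constant factor. It remains so among the \emph{$d$-collapsible} hypergraphs of Wegner \cite{Wegner}, a subclass that still contains all nerves of convex sets in $\R^d$. These are the hypergraphs that can be emptied by repeatedly choosing an edge of size at most $d$ that lies in a unique maximal edge, and deleting all edges containing it.

\begin{theorem}\label{thm:lower}
    For every $d$ and every prime $s$ there is a $d$-Leray hypergraph with $\rho^*\le 2s$ and $\rho>s^d/2$. It is $d$-collapsible, and it is the nerve of a good cover in $\R^{2d-1}$.
\end{theorem}

For $d=2$, almost the same can be achieved without leaving the plane.

\begin{theorem}\label{thm:plane}
    For every power of two $s\ge2$ there is a good cover in $\R^2$ whose nerve has $\rho^*\le4s$ and $\rho=\Omega(s^2/\log s)$.
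\end{theorem}

So the exponent for planar good covers is exactly $2$, while for planar convex sets it is at most $3/2$. Likewise, by Theorem~\ref{thm:lower}, none of Rubin's improvements can be derived from $d$-collapsibility alone.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorems~\ref{thm:lower} and \ref{thm:plane} in Section~\ref{sec:lower}. We first give two reformulations of the upper bound, and then turn to $(p,q)$-theorems in Section~\ref{subsec:pq}.

\begin{corollary}\label{cor:net}
    Let $\F$ be a finite family with a $d$-Leray nerve, let $P$ be a finite nonempty set of points, and let $0<\eps\le 1$. The members of $\F$ that contain at least $\eps|P|$ points of $P$ can be hit by $O(\eps^{-d})$ points.
\end{corollary}

\begin{proof}
    Giving weight $1/(\eps|P|)$ to each point of $P$ shows that the nerve of these members has $\rho^*\le1/\eps$.
\end{proof}

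This applies, for example, to open geodesically convex sets in any $d$-dimensional Hadamard manifold.

For the second reformulation, let $G$ be an arbitrary finite hypergraph with edges of size at least two. By Hochster's formula, the independent sets of $G$ form a $d$-Leray complex if and only if the edge ideal of $G$ has Castelnuovo--Mumford regularity at most $d+1$ (see \cite{KM}). For this complex, $\rho$ and $\rho^*$ are the chromatic number $\chi(G)$ and the fractional chromatic number $\chi_f(G)$.

\begin{corollary}
    If the edge ideal of $G$ has regularity at most $d+1$, then $\chi(G)=O(\chi_f(G)^d)$. The exponent $d$ cannot be lowered.
\end{corollary}

\subsection{Bounds in the $(p,q)$-theorem}\label{subsec:pq}

Keller, Smorodinsky and Tardos \cite{KST} proved the $(p,q)$-theorem for convex sets with the exponent $d\frac{q-1}{q-d}$ and a polylogarithmic factor. Theorem~\ref{thm:main} extends their bound to all $d$-Leray hypergraphs, and in particular to good covers in $\R^d$, with no logarithmic loss.

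\begin{theorem}\label{thm:pq}
    Let $p\ge q\ge d+1$. If $\HH$ is $d$-Leray and $\HH^{(q)}$ has no independent set of size $p$, then
    \[
        \rho(\HH)=O\left(p+(p/q)^{d\frac{q-1}{q-d}}\right).
    \]
    On the other hand, there is such an $\HH$ with $\rho(\HH)=\Omega(p-q+(p/q)^d)$. In particular, if $\log p\le q\le p/2$, then the largest possible value of $\rho(\HH)$ is $\Theta(p+(p/q)^d)$.
\end{theorem}

The proof is in Section~\ref{sec:pq}. For planar good covers, the same argument with Theorem~\ref{thm:plane} gives the lower bound $\Omega((p/q)^2/\log(2p/q))$.

Some cases are not settled here. For fixed $q$, Theorem~\ref{thm:pq} only places the exponent of $p$ between $d$ and $d\frac{q-1}{q-d}$. For $q=d+1$ there is a similar gap for convex sets, where Keller \cite{Keller} recently proved the lower bound $p^{d-o(1)}$. For good covers in $\R^d$ with $d\ge3$, we place the exponent of weak $\eps$-nets between $\lceil d/2\rceil$ and $d$. We do not improve Rubin's bounds for convex sets.

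\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The idea is easiest to see for convex sets in $\R^d$. As in \cite{ABFK}, we build the net greedily: while some set is missed, we add a point that lies in many of the simplices spanned by its points. The difference is in how progress is measured. Take a random sample of $n=\Theta(\rho^*)$ points, and consider the indicator functions of those simplices on the sample that avoid the net. There can be about $n^{d+1}$ such simplices, but as a simplex is determined linearly by its boundary, the functions span a space of dimension at most $n^d$. Every new point lowers this dimension with constant probability.

In Section~\ref{subsec:cells}, we build a $d$-dimensional chain complex that takes the place of $\R^d$. In Section~\ref{subsec:selection}, we prove a selection lemma in it, and in Section~\ref{subsec:final}, we carry out the dimension count. In the whole section, $\HH$ is a fixed $d$-Leray hypergraph with at least one vertex. The empty set counts as an edge, and the edges play the role of points.

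\subsection{A consequence of the Leray property}\label{subsec:cells}

Consider a chain complex of finite-dimensional vector spaces
\[
    0\to E_d\xrightarrow{\partial}E_{d-1}\xrightarrow{\partial}\cdots\xrightarrow{\partial}E_0\xrightarrow{\partial}E_{-1}=\K\to0
\]
with a fixed basis in each $E_i$, $i\ge0$. We call the basis elements of $E_i$ the \emph{$i$-cells}. Suppose that every cell $c$ is labeled with an edge $\lambda(c)$ of $\HH$. For an edge $\sigma$, let $E(\sigma)$ be spanned by $E_{-1}$ and the cells $c$ with $\lambda(c)\supset\sigma$. In particular, $E(\emptyset)$ is the whole complex $E$.

\begin{lemma}\label{lem:cells}
    There is such a labeled complex in which $E(\sigma)$ is an exact subcomplex for every edge $\sigma$.
\end{lemma}

This is a form of Terai's duality between regularity and projective dimension \cite{Terai}. We give a direct proof.

\begin{proof}
    The link of an edge $\sigma$ is $\operatorname{lk}(\sigma)=\{\pi\subset V(\HH)\setminus\sigma:\sigma\cup\pi\in\HH\}$. For a vertex $v\notin S$, the Mayer--Vietoris sequence contains
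    \[
        \tilde H_{i+1}(\HH[S\cup\{v\}])\to\tilde H_i(\operatorname{lk}(v)[S])\to\tilde H_i(\HH[S]).
    \]
    Hence links of vertices are $d$-Leray, and by iteration so are all links.

    We process the edges from the largest to the smallest. When $\sigma$ is reached, let $U$ be spanned by $E_{-1}$ and the cells whose label strictly contains $\sigma$. This is a subcomplex, and we claim that $H_i(U)=0$ for $i\ge d$. Let $L=\operatorname{lk}(\sigma)$, and let a superscript $+$ denote the part of a complex in nonnegative degrees. Alternating sums of inclusions give a sequence of chain complexes
    \[
        \cdots\to\bigoplus_{\pi\in L,\,|\pi|=2}E^+(\sigma\cup\pi)\to\bigoplus_{\pi\in L,\,|\pi|=1}E^+(\sigma\cup\pi)\to U^+\to0.
    \]
    It is exact, because the copies of a cell $c$ form the augmented chain complex of the simplex on $\lambda(c)\setminus\sigma$. By induction, each $E^+(\sigma\cup\pi)$ has homology only in degree $0$, where $\partial$ identifies it with $\K$. As in the usual proof of the nerve theorem, this double complex gives $H_i(U^+)\cong H_i(L)$. For $i\ge d\ge1$ we get $H_i(U)=H_i(U^+)=0$.

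    For every $-1\le i\le d-1$, choose cycles of $U$ that represent a basis of $H_i(U)$. For each of them, add a new $(i+1)$-cell with label $\sigma$ whose boundary is this cycle. This kills the homology of $U$. It creates no new cycles, since the chosen classes are linearly independent. Thus $E(\sigma)$ is exact, and it does not change later, as no later label contains $\sigma$.
\end{proof}

Fix such a complex, and write $[b:c]$ for the coefficient of the cell $c$ in $\partial b$. Since $E(\lambda(b))$ is a subcomplex,
\begin{equation}\label{eq:labels}
    [b:c]\ne0\quad\text{implies}\quad\lambda(b)\subset\lambda(c).
\end{equation}

Next we define the simplices. By a \emph{sequence} we mean a finite sequence of edges of $\HH$, with repetitions allowed. For $i\ge-1$, let $C_i$ be the vector space whose basis is the set of sequences of length $i+1$, and let $\partial$ be the usual alternating sum of deletions of one term. We write $\sigma A$ for the sequence obtained by placing the edge $\sigma$ in front of $A$, and extend this linearly. Then $\partial(\sigma z)=z-\sigma\,\partial z$ for every chain $z$.

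For a nonempty sequence $A$, let $\bigcap A$ be the intersection of its terms. There is a chain map $\Phi\colon C\to E$ that takes the empty sequence to $1$ and satisfies
\[
    \Phi(A)\in E\left(\textstyle\bigcap A\right)
\]
for every nonempty $A$. Indeed, if $\Phi$ is defined on shorter sequences, then $\Phi(\partial A)$ is a cycle in the exact complex $E(\bigcap A)$, and we let $\Phi(A)$ be a chain of this complex with that boundary. Here $E_i=0$ for $i>d$.

For an $i$-cell $c$, let $\varphi_c\colon C_i\to\K$ give the coefficient of $c$ in the image under $\Phi$. As $\Phi$ is a chain map,
\begin{equation}\label{eq:chain}
    \varphi_c\circ\partial=\sum_b[b:c]\,\varphi_b,
\end{equation}
where $b$ runs over the $(i+1)$-cells. For $i=d$ the sum is empty.

We say that an edge $\pi$ \emph{hits} a sequence $A$ if $\Phi(A)$ has a nonzero coefficient at some cell $c$ with $\lambda(c)\subset\pi$. The empty sequence is never hit. Since such a cell has $\lambda(c)\supset\bigcap A$,
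\begin{equation}\label{eq:hit}
    \text{if $\pi$ hits $A$, then }\textstyle\bigcap A\subset\pi.
\end{equation}

\subsection{Selection}\label{subsec:selection}

Let $\delta=1/(3\cdot2^d\,d!)$.

\begin{lemma}\label{lem:selection}
    Let $\mu$ be a probability measure on the edges of $\HH$, and let $\sigma_0,\ldots,\sigma_d$ be independent with distribution $\mu$. There is an edge $\pi$ such that, with probability at least $\delta^{d+1}$, it hits $(\sigma_i,\ldots,\sigma_d)$ for some $i$.
\end{lemma}

In view of \eqref{eq:hit}, this is an analog of B\'ar\'any's first selection lemma \cite{Barany}. The proof follows Gromov's method of filling cochains from the top dimension down \cite{Gromov}; see also Karasev's centerpoint theorem for maps to $d$-dimensional spaces \cite{Karasev}. A cell of $E$ can lie in the boundary of arbitrarily many cells, so it is not enough to keep each filling small. Instead, we make all the fillings around a cell vanish on one common set of sequences.

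Fix an edge $\pi$. We define \emph{$\pi$-heavy} sequences of length at most $d+1$ by backward induction on the length. A sequence $A$ is $\pi$-heavy if $\pi$ hits $A$, or if $A$ has length at most $d$ and
\[
    \mu\{\sigma:\sigma A\text{ is $\pi$-heavy}\}\ge\delta.
\]
A sequence of length at most $d+1$ is \emph{$\pi$-clean} if none of its subsequences is $\pi$-heavy, including itself and the empty one. If $\pi\subset\pi'$, then $\pi'$ hits every sequence that $\pi$ hits. Therefore
\begin{equation}\label{eq:clean}
    \text{if $\pi\subset\pi'$, then every $\pi'$-clean sequence is $\pi$-clean.}
\end{equation}

The next claim is an instance of the principle that a complex is highly connected if all of its small subcomplexes lie in cones (see \cite{Barmak}).

\begin{claim}\label{cl:contraction}
    If the empty sequence is not $\pi$-heavy, then there are linear maps $h_\pi\colon C_i\to C_{i+1}$, $i\ge-1$, such that
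    \begin{enumerate}
        \item $\partial h_\pi+h_\pi\partial$ is the identity,
        \item if $A$ is $\pi$-clean and has length at most $d$, then $h_\pi(A)$ is a linear combination of $\pi$-clean sequences.
    \end{enumerate}
\end{claim}

\begin{proof}
    We define $h=h_\pi$ on sequences $A$ by induction on their length $k$. Let $z=A-h(\partial A)$, where $z=A$ if $k=0$. This is a cycle by the first property for shorter sequences. Thus, for any edge $\sigma$, setting $h(A)=\sigma z$ gives $\partial h(A)=z$, which is the first property for $A$.

    Let $m_0=1$ and $m_k=1+km_{k-1}$, so that $m_k=k!\sum_{j=0}^k1/j!<3\,k!$. For clean $A$ with $k\le d$, we choose $\sigma$ so that $h(A)$ is a combination of at most $m_k$ clean sequences. By induction, $z$ is a combination of at most $m_k$ clean sequences $B$ of length $k$. The sequence $\sigma B$ is clean unless $\sigma B'$ is heavy for one of the at most $2^k$ subsequences $B'$ of $B$. As $B'$ is not heavy, it excludes a set of edges $\sigma$ of measure less than $\delta$. Since $m_k2^k\delta<1$, some $\sigma$ is not excluded.
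\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:selection}]
    Take a $\pi$-heavy sequence of length $k$ and place $d+1-k$ independent random edges in front of it. By backward induction on $k$, the result has a final segment hit by $\pi$ with probability at least $\delta^{d+1-k}$. Hence it is enough to show that the empty sequence is $\pi$-heavy for some $\pi$. Suppose not. Then Claim~\ref{cl:contraction} applies to every edge.

    For $i=d,d-1,\ldots,0$ and every $i$-cell $c$, define linear functions $\theta_c\colon C_i\to\K$ and $\psi_c\colon C_{i-1}\to\K$ by
    \[
        \theta_c=\varphi_c-\sum_b[b:c]\,\psi_b,\qquad\psi_c=\theta_c\circ h_{\lambda(c)},
    \]
    where $b$ runs over the $(i+1)$-cells. We prove by backward induction on $i$ that
    \begin{enumerate}
        \item[(a)] $\theta_c=\psi_c\circ\partial$,
        \item[(b)] $\psi_c$ vanishes on the $\lambda(c)$-clean sequences of length $i$.
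    \end{enumerate}
    By \eqref{eq:chain} and by (a) for the cells $b$,
    \[
        \theta_c\circ\partial=\sum_b[b:c]\,(\varphi_b-\theta_b)=\sum_a\sum_b[a:b][b:c]\,\psi_a=0,
    \]
    where $a$ runs over the $(i+2)$-cells and we used $\partial\partial a=0$. So with $h=h_{\lambda(c)}$ we have $\theta_c=\theta_c\circ(\partial h+h\partial)=\psi_c\circ\partial$, which is (a).

    For (b), let $A$ be a $\lambda(c)$-clean sequence of length $i+1$. Then $\lambda(c)$ does not hit $A$, so $\varphi_c(A)=0$. If $[b:c]\ne0$, then $A$ is $\lambda(b)$-clean by \eqref{eq:labels} and \eqref{eq:clean}, so $\psi_b(A)=0$. Thus $\theta_c(A)=0$, and (b) follows from the second property in Claim~\ref{cl:contraction}.

    Now let $c$ be a $0$-cell. The empty sequence is $\lambda(c)$-clean, so $\psi_c=0$ by (b), and $\theta_c=0$ by (a). Therefore, for any sequence $A$ of length one,
    \[
        \Phi(A)=\sum_c\varphi_c(A)\,c=\sum_c\sum_b[b:c]\,\psi_b(A)\,c=\sum_b\psi_b(A)\,\partial b.
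    \]
    This gives $\partial\Phi(A)=0$, whereas $\partial\Phi(A)=\Phi(\partial A)=1$, a contradiction.
\end{proof}

\subsection{Counting dimensions}\label{subsec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Let $r=\rho^*(\HH)\ge1$. There is a probability measure $\nu$ on the edges such that $\nu\{\sigma:v\in\sigma\}\ge1/r$ for every vertex $v$. Let $n=\lceil2(d+1)r\rceil$, and let $R$ be a list of $n$ independent edges with distribution $\nu$.

    For a set $N$ of edges, let $W(N,R)\subset E_0\oplus\cdots\oplus E_d$ be the span of the vectors $\Phi(A)$, where $A$ runs over the nonempty sequences that have all their terms in $R$ and are not hit by any member of $N$. For $i<d$, the part of $W(N,R)$ in $E_i$ has dimension at most $n^{i+1}\le n^d$. The same bound $n^d$ holds for its part in $E_d$. Indeed, $\partial$ is injective on $E_d$ as $E$ is exact, and it maps this part into the span of the vectors $\Phi(B)$, where $B$ has $d$ terms, all from $R$. So the expectation
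    \[
        w(N)=\mathbb{E}_R\dim W(N,R)
    \]
    satisfies $0\le w(N)\le(d+1)n^d$.

    Suppose that $N$ does not cover a vertex $v$. Let $\mu$ be $\nu$ conditioned on the edges containing $v$, and let $\pi$ be the edge given by Lemma~\ref{lem:selection}. Note that $\pi$ does not depend on $R$. We claim that
    \begin{equation}\label{eq:drop}
        w(N\cup\{\pi\})\le w(N)-\delta^{d+1}/2.
    \end{equation}
    The expected number of draws from $\nu$ until $d+1$ of them contain $v$ is at most $(d+1)r\le n/2$. By Markov's inequality, $R$ has at least $d+1$ terms containing $v$ with probability at least $1/2$. Conditioned on this, the first $d+1$ such terms are independent with distribution $\mu$. So with probability at least $\delta^{d+1}/2$, the edge $\pi$ hits a sequence $A$ whose terms are in $R$ and contain $v$.

    In this case no member of $N$ hits $A$, by \eqref{eq:hit}, so $\Phi(A)\in W(N,R)$. This vector has a nonzero coefficient at some cell $c$ with $\lambda(c)\subset\pi$, while every generator of $W(N\cup\{\pi\},R)$ has coefficient zero at $c$. Thus the inclusion $W(N\cup\{\pi\},R)\subset W(N,R)$, which holds for every $R$, is strict in this case. This proves \eqref{eq:drop}.

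    Start with $N=\emptyset$ and add edges in this way as long as there is an uncovered vertex. By \eqref{eq:drop}, we stop after at most $2(d+1)n^d\delta^{-d-1}=O(r^d)$ steps.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In both constructions, a set is obtained by keeping an arbitrary half of the points of a hyperplane. This device, and the way we count, come from Bhore, Browne and Zheng \cite{BBZ}. To get convex sets, they start from an integer grid and lift it to quadratically many dimensions. We only need contractible intersections, so we can use richer incidence structures in fewer dimensions.

\subsection{Flats over a finite field}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
    By a flat we mean a nonempty affine subspace of $\mathbb{F}_s^d$ of dimension at most $d-1$. The vertices of $\HH$ are the pairs $(F,S)$, where $F$ is a hyperplane of $\mathbb{F}_s^d$ and $S\subset F$ has at least $s^{d-1}/2$ points. A flat $X$ \emph{belongs to} $(F,S)$ if $X\subset F$ and $X\cap S\ne\emptyset$. A set of vertices is an edge if some flat belongs to all of them.

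    Every point of $S$ belongs to $(F,S)$. Giving weight $2/s^{d-1}$ to each of the $s^d$ points shows that $\rho^*(\HH)\le2s$.

    Suppose that one of the flats $X_1,\ldots,X_m$ belongs to each vertex. For every hyperplane $F$, the flats $X_i$ contained in $F$ cover more than half of $F$, as otherwise we could take $S$ to be the uncovered part. Let $t=(s^d-1)/(s-1)$. There are $st$ hyperplanes. A $j$-flat has $s^j$ points and lies in $(s^{d-j}-1)/(s-1)\le t/s^j$ hyperplanes. Therefore
    \[
        st\cdot\frac{s^{d-1}}2<\sum_F\sum_{i:\,X_i\subset F}|X_i|\le mt,
    \]
    and $\rho(\HH)>s^d/2$.

    The chains of flats form a simplicial complex of dimension $d-1$, which embeds in $\R^{2d-1}$. To each vertex of $\HH$, assign the subcomplex induced by the flats that belong to it. The nerve of these subcomplexes is $\HH$. For an edge $\sigma$, let $X(\sigma)$ be the intersection of its hyperplanes, with $X(\emptyset)=\mathbb{F}_s^d$. If $\sigma\ne\emptyset$, then $X(\sigma)$ belongs to all the vertices of $\sigma$ and contains every other such flat. Thus every nonempty intersection of our subcomplexes is a cone, and they form a good cover. Any union of them has dimension at most $d-1$, so $\HH$ is $d$-Leray over every field by the nerve theorem.

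    Finally, we show that $\HH$ is $d$-collapsible. Order its vertices. The \emph{basis} of an edge $\sigma$ consists of those $v\in\sigma$ whose hyperplane does not contain $X(\{u\in\sigma:u<v\})$. Its size is the codimension of $X(\sigma)$, which is at most $d$, and it is the lexicographically first subset of $\sigma$ of this size with intersection $X(\sigma)$. The edges with a given nonempty basis $\beta$ are exactly the sets between $\beta$ and $\beta'$, where $\beta'$ is obtained by adding to $\beta$ every vertex $v$ such that $X(\beta)$ belongs to $v$ and the hyperplane of $v$ contains $X(\{u\in\beta:u<v\})$. List the bases by decreasing size, and lexicographically within each size. The basis of an edge containing $\beta$ is either $\beta$ or comes earlier. Hence, if we delete the edges in the order of their bases, then at the turn of $\beta$ the remaining edges containing $\beta$ are exactly those between $\beta$ and $\beta'$. Each step is therefore a permitted collapse.
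\end{proof}

\subsection{Digital lines in the plane}

The Szemer\'edi--Trotter theorem prevents us from using the same construction with lines in $\R^2$. It does not apply to curves that may share an arc. We use the consistent digital segments of Christ, P\'alv\"olgyi and Stojakovi\'c \cite{CPS}, in sheared coordinates, and thicken them.

Let $s=2^k$ and $T=\{0,\ldots,s-1\}$. For $t\in T$, let $\bar t\in T$ be obtained by reversing the $k$ binary digits of $t$. For $a,b\in T$, define
\[
    y_{a,b}(t)=b+|\{u:1\le u\le t,\ \bar u<a\}|\qquad(t\in T).
\]
Let $S\subset T$ with $|S|\ge s/2$. Define $f=f_{a,S}$ on $T$ from right to left, as follows. Put $f(t)=s$ for all $t\in S$. If $s-1\notin S$, put $f(s-1)=a$. If $1\le t\le s-1$ and $t-1\notin S$, put
\begin{equation}\label{eq:f}
    f(t-1)=\begin{cases}f(t)&\text{if }\bar t<a,\\ \min\{f(t),\bar t\}&\text{if }\bar t\ge a.\end{cases}
\end{equation}
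Then $a\le f(t)\le s$ for every $t$. Let $g$ and $h$ be the functions on $[0,s-1]$ that are linear between consecutive integers and satisfy
\[
    g(t)=2s\,y_{a,b}(t)+a,\qquad h(t)=2s\,y_{a,b}(t)+f(t)\qquad(t\in T).
\]
Our family $\F$ consists of the compact polyhedra
\[
    K_{a,b,S}=\{(x,z):0\le x\le s-1,\ g(x)\le z\le h(x)\}.
\]

\begin{claim}\label{cl:good}
    The family $\F$ is a good cover.
\end{claim}

\begin{proof}
    Take two members $K$ and $K'$ with $a\le a'$, where primes mark the data of $K'$. They meet above $x$ if and only if $g'(x)\le h(x)$ and $g(x)\le h'(x)$. We show that these $x$ form a possibly empty interval. If $a=a'$, then $g'-g=2s(b'-b)$, so the sets meet above every $x$ if $b=b'$, and are disjoint otherwise.

    Let $a<a'$, and let $\Delta=y_{a',b'}-y_{a,b}$. Then $\Delta(t)-\Delta(t-1)$ is $1$ if $a\le\bar t<a'$, and $0$ otherwise. For $t\in T$, we have $g(t)\le h'(t)$ if and only if $\Delta(t)\ge0$, and this holds on a final segment of $T$. We have $g'(t)\le h(t)$ if and only if
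    \[
        \Delta(t)<0,\qquad\text{or}\qquad\Delta(t)=0\text{ and }f(t)\ge a'.
    \]
    If this holds at $t\ge1$, then it also holds at $t-1$. This is clear if $\Delta(t-1)<0$. Otherwise $\Delta(t-1)=\Delta(t)=0$, so $f(t)\ge a'$, and $\bar t<a$ or $\bar t\ge a'$. Then $f(t-1)\ge a'$, either by \eqref{eq:f} or because $f(t-1)=s$. Hence $g'\le h$ holds on an initial segment of $T$. By linearity between integers, each of the two inequalities defines an interval of $[0,s-1]$, and so does their conjunction.

    Pairwise intersecting segments on a line have a common point. So for any subfamily, the $x$ above which all of its members meet form an interval $J$. Their intersection is the region over $J$ between the continuous functions $\max g\le\min h$, which is empty or contractible.
\end{proof}

Every point $P$ of a member of $\F$ with integer coordinates has the form $P=(t,2sy+c)$, with $t\in T$ and integers $y$ and $0\le c\le s$. Such a point can lie in $K_{a,b,S}$ only if $y_{a,b}(t)=y$ and $a\le c$. If $a$ and $b$ satisfy these two conditions, we say that $P$ \emph{blocks} the following elements of $T$ for $(a,b)$: all of them if $c=a$, and those among $t,t+1,\ldots,t+m-1$ if $c>a$, where $m=\lfloor4s/(c-a)\rfloor$. For other pairs it blocks nothing.

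\begin{claim}\label{cl:block}
    If $P\in K_{a,b,S}$, then $P$ blocks some element of $S$ for $(a,b)$.
\end{claim}

\begin{proof}
    We may assume that $c>a$. Suppose that none of $t,\ldots,t+m-1$ is in $S$. We show that $f(t)<c$, which contradicts $P\in K_{a,b,S}$.

    Let $j$ be maximal with $2^{j+1}-1\le c-a$. Then $2^j>(c-a)/4$, and $\{a,\ldots,c-1\}$ contains a block of $2^j$ consecutive integers starting at a multiple of $2^j$. The $u\in T$ for which $\bar u$ is in this block are those in one residue class modulo $s/2^j$. As $s/2^j\le m$, this class contains an integer $u$ with $t<u\le t+m$.

    If $u\le s-1$, then $a\le\bar u<c$ and none of $t,\ldots,u-1$ is in $S$, so \eqref{eq:f} gives $f(t)\le f(u-1)\le\bar u<c$. If $u\ge s$, then none of $t,\ldots,s-1$ is in $S$, so $f(t)\le f(s-1)=a<c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
    By Claim~\ref{cl:good}, $\F$ is a good cover. Each of its members contains at least $s/2$ of the $2s^2$ points $(t,2sy+s)$ with $t\in T$ and $y\in\{0,\ldots,2s-1\}$. Hence $\rho^*\le4s$.

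    Let $N$ be a set of points that hits every member of $\F$. We first replace it with at most $4|N|$ integer points. Let $(x,z)\in N$ with $t-1<x<t$ for an integer $t$. On $[t-1,t]$, the lower boundary of any member has slope $0$ or $2s$, and its thickness $h-g$ is linear. If the member contains $(x,z)$, then we can move this point parallel to the lower boundary, to an end of $[t-1,t]$ where the thickness is largest, without leaving the member. So $(x,z)$ can be replaced with four points, one for each slope and each end. After this, we round the second coordinates down, which is harmless as $g$ and $h$ take integer values on $T$, and we discard the points that lie in no member.

    For a given point $P$ and a given $a$, at most one $b$ satisfies $y_{a,b}(t)=y$. So the number of elements that $P$ blocks, summed over all pairs $(a,b)$, is at most
    \[
        s+\sum_{\ell=1}^s\frac{4s}{\ell}\le s(5+4\ln s).
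    \]
    For each of the $s^2$ pairs $(a,b)$, our points together block more than $s/2$ elements. Otherwise we could take $S$ to be the set of unblocked elements, and $K_{a,b,S}$ would be missed by Claim~\ref{cl:block}. Therefore $4|N|\cdot s(5+4\ln s)>s^3/2$, that is, $|N|>s^2/(40+32\ln s)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:pq}}\label{sec:pq}

We follow the route of Alon and Kleitman \cite{AK}, as refined by Keller, Smorodinsky and Tardos \cite{KST}. The fractional Helly theorem is used in the following form, which is a consequence of the upper bound theorem for $d$-Leray complexes.\footnote{For a short derivation over any field, extend the field to an infinite one. The Stanley--Reisner ring of $\HH$ has regularity at most $d$, so as a module over a linear system of parameters, which has at most $m$ elements, it is generated in degrees at most $d$. This gives the bound $\sum_{i=0}^d\binom{n+i-1}{i}\binom{m+q-i-1}{q-i}$, which is equally good in the limit taken below.}

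\begin{theorem}[Kalai \cite{Kalai}; see also {\cite[Section 2]{BK}}]\label{thm:ubt}
    Let $q\ge d+1$. If a $d$-Leray hypergraph has $n$ vertices and no edge with more than $m$ vertices, then it has at most $\sum_{i=0}^d\binom ni\binom m{q-i}$ edges of size $q$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:pq}]
    Let $x=p/q$ and $\gamma=\frac{q-1}{q-d}$, so $1\le\gamma\le d$. As $q\le(d+1)^{q-d}$, we have $q^{\gamma-1}\le(d+1)^{d-1}$.

    Choose weights $0\le w(v)\le1/q$ on the vertices, such that every edge has weight at most $1$ and the total weight $W$ is as large as possible. We may take the weights to be rational. We claim that $W=O(x^\gamma)$, and for this we may assume that $W\ge2x$.

    For a common denominator $M$ of the weights, replace every vertex $v$ with $Mw(v)$ copies. A set of copies is an edge if the originals form an edge. The new hypergraph is $d$-Leray, as each of its induced subcomplexes is homotopy equivalent to one of $\HH$. It has $MW$ vertices, and its edges have at most $M$ vertices. Applying Theorem~\ref{thm:ubt}, dividing by $M^q$ and letting $M\to\infty$, we get
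    \[
        \sum_{\sigma\in\HH^{(q)}}\prod_{v\in\sigma}w(v)\le\sum_{i=0}^d\frac{W^i}{i!\,(q-i)!}\le\frac{3W^d}{(q-d)!}.
    \]
    Select every vertex $v$ of $\HH$ independently with probability $2p\,w(v)/W\le1$, and then delete one vertex from every selected edge of size $q$. What remains is independent in $\HH^{(q)}$, so it has fewer than $p$ vertices. Taking expectations,
    \[
        2p-\left(\frac{2p}W\right)^q\frac{3W^d}{(q-d)!}<p,\qquad\text{that is,}\qquad W^{q-d}<\frac{6(2p)^{q-1}}{(q-d)!}.
    \]
    Since $(q-d)!\ge((q-d)/e)^{q-d}$ and $q-d\ge q/(d+1)$, this gives $W=O(p^\gamma/q)=O(q^{\gamma-1}x^\gamma)=O(x^\gamma)$, as claimed.

    By linear programming duality, there are nonnegative numbers $y(\sigma)$ for the edges and $u(v)$ for the vertices such that
    \[
        \sum_\sigma y(\sigma)+\frac1q\sum_vu(v)=W\qquad\text{and}\qquad u(v)+\sum_{\sigma\ni v}y(\sigma)\ge1\text{ for every }v.
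    \]
    At most $2qW$ vertices have $u(v)\ge1/2$, and we cover these one by one. The others span a $d$-Leray hypergraph with $\rho^*\le2W$. By Theorem~\ref{thm:main},
    \[
        \rho(\HH)=O(qx^\gamma+x^{d\gamma}).
    \]
    If $d=1$ or $x\le q$, then $qx^\gamma=px^{\gamma-1}=O(p)$. Otherwise $qx^\gamma\le x^{\gamma+1}\le x^{d\gamma}$. This proves the upper bound.

    For the lower bound, a simplex on $q$ vertices together with $p-q$ isolated vertices has $\rho=p-q+1$. This is enough if $x<4$. If $x\ge4$, take also the hypergraph of Theorem~\ref{thm:lower} for a prime $s$ with $x/4\le s\le x/2$, repeating vertices if necessary to have at least $p$ of them. At least a $\frac1{2s}$-fraction of the points of $\mathbb{F}_s^d$ belongs to each vertex. So for any $p$ vertices, some point belongs to at least $\frac p{2s}\ge q$ of them, while $\rho>s^d/2=\Omega(x^d)$. The better of the two examples gives $\Omega(p-q+x^d)$.

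    Finally, if $q\ge\log p$, then $x^{\gamma-1}\le p^{(d^2-1)/q}=O(1)$, and if $q\le p/2$, then $p-q\ge p/2$. When both hold, the two bounds agree up to a constant factor.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFK} N. Alon, I. B\'ar\'any, Z. F\"uredi, and D. J. Kleitman. Point selections and weak $\eps$-nets for convex hulls. \emph{Combin. Probab. Comput.}, 1:189--200, 1992.

\bibitem{AKMM} N. Alon, G. Kalai, J. Matou\v{s}ek, and R. Meshulam. Transversal numbers for hypergraphs arising in geometry. \emph{Adv. in Appl. Math.}, 29:79--101, 2002.

\bibitem{AK} N. Alon and D. J. Kleitman. Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem. \emph{Adv. Math.}, 96:103--112, 1992.

\bibitem{Barany} I. B\'ar\'any. A generalization of Carath\'eodory's theorem. \emph{Discrete Math.}, 40:141--152, 1982.

\bibitem{BK} I. B\'ar\'any and G. Kalai. Helly-type problems. \emph{Bull. Amer. Math. Soc.}, 59:471--502, 2022.

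\bibitem{Barmak} J. A. Barmak. Connectivity of ample, conic, and random simplicial complexes. \emph{Int. Math. Res. Not.}, 2023.

\bibitem{BBZ} S. Bhore, R. Browne, and D. W. Zheng. Strong lower bounds for weak epsilon-nets. arXiv:2610.40982, 2026.

\bibitem{CEGGSW} B. Chazelle, H. Edelsbrunner, M. Grigni, L. Guibas, M. Sharir, and E. Welzl. Improved bounds on weak $\eps$-nets for convex sets. \emph{Discrete Comput. Geom.}, 13:1--15, 1995.

\bibitem{CHJL} M. Cho, A. F. Holmsen, A. Jung, and H. Liu. Strong invariants and Tverberg numbers in convexity spaces. arXiv:2607.29403, 2026.

\bibitem{CPS} T. Christ, D. P\'alv\"olgyi, and M. Stojakovi\'c. Consistent digital line segments. \emph{Discrete Comput. Geom.}, 47:691--710, 2012.

\bibitem{Gromov} M. Gromov. Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry. \emph{Geom. Funct. Anal.}, 20:416--526, 2010.

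\bibitem{HL} A. F. Holmsen and D. Lee. Radon numbers and fractional Helly theorems. \emph{Israel J. Math.}, 241:433--447, 2021.

\bibitem{JP} A. Jung and D. P\'alv\"olgyi. A note on infinite versions of $(p,q)$-theorems. arXiv:2412.04066, 2024.

\bibitem{Kalai} G. Kalai. Algebraic shifting. In \emph{Computational Commutative Algebra and Combinatorics}, Adv. Stud. Pure Math. 33, pages 121--163, 2002.

\bibitem{KM} G. Kalai and R. Meshulam. Intersections of Leray complexes and regularity of monomial ideals. \emph{J. Combin. Theory Ser. A}, 113:1586--1592, 2006.

\bibitem{Karasev} R. Karasev. A topological central point theorem. \emph{Topology Appl.}, 159:864--868, 2012.

\bibitem{Keller} C. Keller. Improved lower bound on the Hadwiger--Debrunner numbers. arXiv:2611.29166, 2026.

\bibitem{KS} C. Keller and S. Smorodinsky. A colorful extension of VC-dimension and geometric applications. arXiv:2607.10496, 2026.

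\bibitem{KST} C. Keller, S. Smorodinsky, and G. Tardos. Improved bounds on the Hadwiger--Debrunner numbers. \emph{Israel J. Math.}, 225:925--945, 2018.

\bibitem{Rubin2} N. Rubin. An improved bound for weak epsilon-nets in the plane. \emph{J. ACM}, 69(5), 2022.

\bibitem{RubinD} N. Rubin. Stronger bounds for weak epsilon-nets in higher dimensions. In \emph{Proc. STOC}, 2021. Corrected full version: arXiv:2104.12654.

\bibitem{Terai} N. Terai. Alexander duality theorem and Stanley--Reisner rings. \emph{S\=urikaisekikenky\=usho K\=oky\=uroku}, 1078:174--184, 1999.

\bibitem{Wegner} G. Wegner. $d$-collapsing and nerves of families of convex sets. \emph{Arch. Math.}, 26:317--321, 1975.

\end{thebibliography}

\end{document}
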